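\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Local noncollapsing for mean-convex flows without a pinching assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every mean-convex mean curvature flow in a ball is noncollapsed in the region it sweeps out, with no assumption on the curvature of the initial or boundary data. We also show that the local noncollapsing estimate of Brendle and Naff requires only mean convexity at positive times, and that it holds with an asymptotically sharp constant. Applications to noncompact and ancient solutions are given.
\end{abstract}
\maketitle

\section{Introduction}

The regularity theory of mean-convex mean curvature flow rests on the fact that embedded solutions do not collapse. For closed hypersurfaces, this goes back to White \cite{Whi00,Whi03}. Sheng and Wang \cite{SW09} and Andrews \cite{And12} expressed it as a lower bound for the inscribed radius, and Brendle \cite{Bre15} found the sharp constant. Haslhofer and Kleiner \cite{HK17} developed a local theory for flows that are already known to be noncollapsed.

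In this paper, a \emph{solution in $U$}, where $U$ is an open ball or $\mathbb{R}^{n+1}$, is a smooth family of relatively closed domains $K_t \subset U$ whose boundaries $M_t$ move by mean curvature flow and have a properly embedded space-time track. We allow $M_t$ to be disconnected or empty. Let $\nu$ be the outward unit normal, and put
\[\mu^\pm(x,t) := \sup_{y \in M_t \setminus \{x\}} \frac{\pm 2 \, \langle x-y,\nu(x,t) \rangle}{|x-y|^2}.\]
Thus, $\mu^+$ is the reciprocal of the inscribed radius, and $\mu^-$ is its exterior counterpart. Noncollapsing is an inequality of the form $\mu^+ \leq \Lambda H$, and two-sided noncollapsing means that $\mu^- \leq \Lambda H$ as well.

Brendle and Naff \cite{BN21} proved a local estimate of this kind. They consider a solution in $B_{3R}(0)$ which satisfies $\mu^+ \leq \Lambda H$ in a smaller ball at the initial time. Assuming that $|A| \leq \Lambda H$ and $R^{-1} \leq \Lambda H$ in that ball \emph{at all times}, they obtain $\mu^+ \leq 2(2+6n)^4 \Lambda H$ in the interior. The local convexity estimates of Langford \cite{Lan21} and Cheng \cite{Che26} likewise assume curvature pinching along the lateral boundary.

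Our first result needs neither pinching nor initial noncollapsing.

\begin{theorem}
\label{swept.thm}
Let $M_t$, $t \in [0,T]$, be a solution in $B_r(0)$ with $H>0$. Suppose that $M_0 \cap B_r(0) = \emptyset$. Then
\[\max \{r^{-1},\mu^+(x,t),\mu^-(x,t)\} \leq e^{C t/r^2} \, H(x,t)\]
for all $t \in [0,T]$ and all $x \in M_t \cap B_{\frac{r}{2}}(0)$, where $C$ depends only on $n$.
\end{theorem}

A mean-convex flow moves off its initial hypersurface at once. Hence, Theorem \ref{swept.thm} applies to \emph{every} mean-convex solution at every point $(x,t)$ with $t>0$: we center the ball at $x$ and take $r = \min\{\dist(x,M_0),\dist(x,\partial U)\}$. In particular, a first singularity which forms in an open set where $H>0$ is noncollapsed, in every dimension and whatever happens outside that set.

The exponential dependence on $t/r^2$ is optimal. Indeed, the hairclip solution of curve shortening flow gives the solution $K_t = \{\sinh |x_{n+1}| \leq e^{1-t} \cos x_1\}$ in $B_1(0)$. It satisfies $H>0$ and $M_0 = \emptyset$, while $H \leq e^{1-t}$ and $\mu^+ \geq e^{t-1}$ on the $x_{n+1}$-axis.

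Our second result removes the two assumptions that \cite{BN21} makes at positive times, keeping only $H>0$.

\begin{theorem}
\label{initial.thm}
Let $R \geq r > 0$ and $\Lambda>0$. Let $M_t$, $t \in [0,T]$, be a solution in $B_{3R}(0)$ with $H>0$ in $B_r(0)$. Suppose that $\max\{R^{-1},\mu^+\} \leq \Lambda H$ on $M_0 \cap B_r(0)$. Then
\[\max\{R^{-1},\mu^+(x,t)\} \leq \Big ( \Lambda + C \, e^{-\frac{r^2}{64(n+1)t}} \Big ) \, H(x,t)\]
for all $t \in (0,T]$ and all $x \in M_t \cap B_{\frac{r}{2}}(0)$. Here, $C$ depends only on $n$, $\Lambda$, and an upper bound for $T/r^2$. The same holds if $\mu^+$ is replaced by $\max\{\mu^+,\mu^-\}$ in both the assumption and the conclusion.
\end{theorem}

The condition $R^{-1} \leq \Lambda H$ at time $0$ ensures that the initial inscribed balls lie in the region where the flow is defined. There is no restriction on $T/r^2$, and the constant tends to the optimal value $\Lambda$ as $t/r^2 \to 0$. On the other hand, $C$ is obtained by compactness. We do not know whether it can be taken linear in $\Lambda$, as it is under the stronger assumptions of \cite{BN21}.

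The proof of Theorem \ref{swept.thm} has three ingredients. The first is a lower bound for $H$. This amounts to an interior gradient estimate for the arrival time, and we adapt the method of Bombieri, De Giorgi, and Miranda \cite{BDM69} and Trudinger \cite{Tru72}. The second is the observation that Brendle's evolution inequality \cite{Bre15} makes $\log(\max\{\mu^+,\mu^-\}/H)$ a subsolution of the heat equation with no drift term. The third is an $L^1$ bound for this function, which we obtain from the volume of thin tubular neighborhoods of $M_t$. The area comparisons used here are forms of White's one-sided minimization \cite{Whi00}. To prove Theorem \ref{initial.thm}, it remains to treat points which have barely moved. For these we prove a version of the halfspace convergence theorem of \cite{HK17} which uses interior balls only.

We next describe some consequences. First, the constant in Theorem \ref{swept.thm} becomes sharp where the curvature is large.

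\begin{corollary}
\label{sharp}
In the setting of Theorem \ref{swept.thm}, given $\varepsilon>0$, we have
\[\mu^+ \leq (1+\varepsilon) H + C r^{-1}, \qquad \mu^- \leq \varepsilon H + C r^{-1}\]
on $M_t \cap B_{\frac{r}{4}}(0)$, where $C$ depends only on $n$, $\varepsilon$, and an upper bound for $T/r^2$.
\end{corollary}

This follows from \cite[Theorem 1.3]{HK15}. That theorem gives, for all $\varepsilon$ and $\Lambda$, a constant $\eta$ with the following property: if a flow is two-sided noncollapsed with constant $\Lambda$ in $B_{\eta\rho}(x) \times (t-\eta^2\rho^2,t]$ and $H(x,t) \leq \rho^{-1}$, then $\mu^+(x,t) \leq (1+\varepsilon)\rho^{-1}$ and $\mu^-(x,t) \leq \varepsilon \rho^{-1}$. We put $M_t = \emptyset$ for $t<0$, use Theorem \ref{swept.thm}, and take $\rho^{-1} = H(x,t)+4\eta r^{-1}$.

\begin{corollary}
\label{noncompact}
Let $M_t$, $t \in [0,T]$, be a solution in $\mathbb{R}^{n+1}$ with $H>0$. If $\mu^+ \leq \Lambda H$ on $M_0$, then $\mu^+ \leq \Lambda H$ on $M_t$ for all $t$. The same holds for $\max\{\mu^+,\mu^-\}$.
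\end{corollary}

To see this, we apply Theorem \ref{initial.thm}, with $R \geq r$ so large that $R^{-1} \leq \Lambda H$ on $M_0 \cap B_r(0)$, and let $r \to \infty$. For noncompact flows of bounded curvature, the preservation of noncollapsing was shown in \cite{Che16}.

\begin{corollary}
\label{ancient}
Let $M_t$, $t \in (-\infty,0]$, be a solution in $\mathbb{R}^{n+1}$ with $H>0$ and $M_0 \neq \emptyset$. The following are equivalent:
\begin{itemize}
\item[(a)] $\limsup_{t \to -\infty} (-t)^{-\frac{1}{2}} \dist(0,M_t) > 0$.
\item[(b)] There exist a constant $\Lambda$ and times $t_j \to -\infty$ such that $\mu^+ \leq \Lambda H$ on $M_{t_j} \cap B_{\sqrt{-t_j}}(0)$.
\item[(c)] Each $K_t$ is convex, and $\mu^+ \leq H$ everywhere.
\end{itemize}
\end{corollary}

If (a) holds, Corollary \ref{sharp} applies in arbitrarily large balls with $T/r^2$ bounded. This gives $\mu^+ \leq H$ and $\mu^- \leq 0$, hence (c). Clearly, (c) implies (b). If (b) holds, Theorem \ref{initial.thm} gives $\mu^+ \leq \Lambda' H$ everywhere for some $\Lambda'$. After a translation, $0 \in M_0$. If (a) were false, Lemma \ref{flat} below would apply to the flows $j^{-1} M_{j^2(t-1)}$, $t \in [0,1]$, and would give $j H(0,0) \to 0$. This is impossible.

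Ancient solutions which are assumed to be convex were treated in \cite{BN21} and by Bourni, Langford, and Lynch \cite{BLL23}, building on work of X.-J. Wang \cite{Wan11}. Cheng \cite{Che26} proved convexity assuming $|A| \leq \Lambda H$ and Euclidean area growth. Bamler and Lai \cite{BL25} have classified the ancient flows which are asymptotic to a cylinder. Corollary \ref{ancient} overlaps with these results, but does not rely on them.

\section{Auxiliary results}

Let $\lambda_1 \leq \hdots \leq \lambda_n$ be the principal curvatures. We write $\nabla$ for the derivative on $M_t$ and $D$ for the Euclidean derivative. At points $x$ such that $\bar{B}_{2\rho}(x) \subset U$, we define
\[\mu_\rho^\pm := \max\{\rho^{-1},\mu^\pm\}.\]
This depends only on $M_t \cap B_{2\rho}(x)$. The quotient defining $\mu^\pm$ tends to $\pm A(\xi,\xi)$ as $y$ approaches $x$ from the direction $\xi$. Therefore, $\mu_\rho^\pm$ is continuous, and $\pm\lambda_i \leq \mu_\rho^\pm$. If $s \leq 1/\mu_\rho^\pm(x,t)$, the open ball $B_s(x \mp s\nu)$ is disjoint from $M_t$.

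If $H>0$ in a ball $B$, then $K_t \cap B$ lies in the interior of $K_s$ for $s<t$. The hypersurfaces $M_t \cap B$ foliate a set $\Omega$. We may view $\nu$ and $H$ as functions on $\Omega$, and $\operatorname{div} \nu = H$. The coarea formula gives
\begin{equation}
\label{coarea}
\int \Big ( \int_{M_t \cap B} \zeta H \Big ) \, dt = \int_\Omega \zeta \, dx.
\end{equation}

\begin{lemma}
\label{distance}
Fix a point $p$, and let $d(t) = \dist(p,M_t)$. Consider a time interval on which $d(t)>0$ and $\bar{B}_{d(t)}(p) \subset U$. For almost every $t$ in this interval, each point $x \in M_t$ nearest to $p$ satisfies $x-p = \pm d(t) \, \nu(x,t)$ and $d'(t) = \mp H(x,t)$. The upper sign applies if $p \in K_t$.
\end{lemma}

\textbf{Proof.}
The function $d$ is locally Lipschitz. Suppose that it is differentiable at $t$, and let $x(s)$ be the normal trajectory through $x$. Then $d(s) \leq |x(s)-p|$, with equality at $s=t$. Hence, both sides have the same derivative at $t$. \\

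The following inequality is due to Brendle \cite{Bre15} in the main case; see also \cite{And12,ALM13}. We need it in the degenerate cases as well.

\begin{lemma}
\label{two.point}
Let $\Phi$ be a smooth function such that $\Phi \geq \mu_\rho^\pm$ near $(\bar{x},\bar{t})$ for $t \leq \bar{t}$, with equality at $(\bar{x},\bar{t})$. Suppose that $N>0$ and $\Phi \mp \lambda_i \leq N\Phi$ at $(\bar{x},\bar{t})$ for all $i$. Then, at $(\bar{x},\bar{t})$,
\[\frac{\partial \Phi}{\partial t} - \Delta \Phi - |A|^2 \, \Phi + \frac{2}{N} \, \frac{|\nabla \Phi|^2}{\Phi} \leq 0.\]
\end{lemma}

\textbf{Proof.}
The sign of $H$ plays no role here, so by reversing $\nu$ we may take the upper sign. If $\Phi(\bar{x},\bar{t}) = \rho^{-1}$, then $\Phi$ has a minimum at that point, and the assertion is clear. We therefore assume that $\Phi(\bar{x},\bar{t}) > \rho^{-1}$. The function
\[Z(x,y,t) := \frac{1}{2} \, \Phi(x,t) \, |x-y|^2 - \langle x-y,\nu(x,t) \rangle\]
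is nonnegative for $(x,t)$ near $(\bar{x},\bar{t})$ with $t \leq \bar{t}$ and for all $y \in M_t$.

Suppose first that $\Phi > \lambda_n$ at $(\bar{x},\bar{t})$. Then $Z(\bar{x},\bar{y},\bar{t})=0$ for some $\bar{y} \neq \bar{x}$. We use normal coordinates given by a principal frame $e_i$ at $\bar{x}$, and by its reflection across $(\bar{x}-\bar{y})^\perp$ at $\bar{y}$. The calculation in \cite[Proposition 2.3]{Bre15}, which is also used in \cite{BN21}, gives
\begin{align*}
0 &\geq \frac{\partial Z}{\partial t} - \sum_{i=1}^n \Big ( \frac{\partial}{\partial x_i} + \frac{\partial}{\partial y_i} \Big )^2 Z \\
&= \frac{|\bar{x}-\bar{y}|^2}{2} \, \Big ( \frac{\partial \Phi}{\partial t} - \Delta \Phi - |A|^2 \, \Phi + 2 \sum_{i=1}^n \frac{(\nabla_i \Phi)^2}{\Phi-\lambda_i} \Big ).
\end{align*}
This implies the assertion.

Suppose next that $\Phi = \lambda_n$ at $(\bar{x},\bar{t})$. The tensor $S = \Phi g - A$ is nonnegative, and it has a unit null vector $\xi$ at $(\bar{x},\bar{t})$. Consequently, $\nabla \Phi = (\nabla A)(\xi,\xi)$ at that point. Along the geodesic $\gamma$ with $\gamma'(0)=\xi$, we have
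\[0 \leq Z(\bar{x},\gamma(s),\bar{t}) = -\frac{s^3}{6} \, (\nabla_\xi A)(\xi,\xi) + O(s^4).\]
Thus, $\nabla_\xi \Phi = 0$. Let $V = \frac{\nabla \Phi}{N\Phi}$, evaluated at $(\bar{x},\bar{t})$. The Codazzi equations give $(\nabla_\xi S)(\xi,V) = -\nabla_V \Phi$. We extend $\xi$ so that $\nabla_k \xi = \langle \xi,e_k \rangle V$ at $(\bar{x},\bar{t})$. In an evolving orthonormal frame, $A$ satisfies $(\partial_t-\Delta) A = |A|^2 A$. Hence,
\[0 \geq (\partial_t-\Delta) \big ( S(\xi,\xi) \big ) = \frac{\partial \Phi}{\partial t} - \Delta \Phi - |A|^2 \, \Phi + 4 \, \nabla_V \Phi - 2 \, S(V,V).\]
Since $S(V,V) \leq N\Phi \, |V|^2$, this completes the proof of Lemma \ref{two.point}. \\

\begin{lemma}
\label{subsolution}
Suppose that $H>0$. If $\mu = \max\{\mu_\rho^+,\mu_\rho^-\}$, then $\log(\mu/H)$ is a viscosity subsolution of the heat equation on $M_t$. If $\mu = \mu_\rho^+$ or $\mu = \max\{\mu_\rho^+,\mu_\rho^-\}$, then so is $(\mu/H)^n$.
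\end{lemma}

\textbf{Proof.}
Suppose that $f$ is smooth and touches $\log(\mu/H)$ from above. We apply Lemma \ref{two.point} to $\Phi = e^f H$. In the two-sided case, $|\lambda_i| \leq \Phi$, so we may take $N=2$. If $\mu=\mu_\rho^+$, then $\Phi-\lambda_i \leq n\Phi-H$, so we may take $N=n$. Using $(\partial_t-\Delta) \log H = |A|^2 + |\nabla \log H|^2$, we obtain
\begin{align*}
(\partial_t-\Delta) f
&\leq \Big ( 1-\frac{2}{N} \Big ) \, |\nabla \log \Phi|^2 - |\nabla \log \Phi - \nabla f|^2 \\
&\leq \Big ( \frac{N}{2}-1 \Big ) \, |\nabla f|^2.
\end{align*}
For $N=2$, the right hand side vanishes. In both cases it is at most $n \, |\nabla f|^2$, which means that $(\partial_t-\Delta) e^{nf} \leq 0$. \\

Finally, we recall the mean value inequality; cf. \cite[Chapter 4]{Eck04}.

\begin{lemma}
\label{mean.value}
Let $x_0 \in M_{t_0}$, and let $f \geq 0$ be a continuous viscosity subsolution of the heat equation on $M_t \cap B_1(x_0)$, $t \in [t_0-1,t_0]$. Then
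\[f(x_0,t_0) \leq C(n) \int_{t_0-1}^{t_0} \int_{M_t \cap B_1(x_0)} f.\]
\end{lemma}

\textbf{Proof.}
For linear degenerate elliptic equations with smooth coefficients, continuous viscosity subsolutions are distributional subsolutions \cite{Ish95}. Hence, $\frac{d}{dt} \int_{M_t} f\zeta \leq \int_{M_t} f \, (\partial_t+\Delta-H^2) \zeta$ for smooth $\zeta \geq 0$ with compact spatial support. Let $G = (4\pi(t_0-t))^{-\frac{n}{2}} e^{-\frac{|x-x_0|^2}{4(t_0-t)}}$. Huisken's identity \cite{Hui90} states that $(\partial_t+\Delta-H^2) G = -|W|^2 G$, where $W = -H\nu - D^\perp \log G$. Let $\phi=\chi^2$, where $\chi$ is an ambient cutoff function which equals $1$ near $(x_0,t_0)$ and vanishes near the parabolic boundary. Then
\begin{align*}
(\partial_t+\Delta-H^2)(\phi G)
&= G \, \big ( \phi_t + \operatorname{tr}_{TM_t} D^2 \phi + 2 \langle W,D\phi \rangle - \phi |W|^2 \big ) + 2 \langle D\phi,DG \rangle \\
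&\leq G \, \big ( \phi_t + \operatorname{tr}_{TM_t} D^2 \phi + 4 |D\chi|^2 \big ) + 2 \langle D\phi,DG \rangle \leq C(n).
\end{align*}
Since $\int_{M_t} f\phi G \to f(x_0,t_0)$ as $t \to t_0$, the assertion follows.

\section{Proof of Theorem \ref{swept.thm}}

Given $x \in M_t \cap B_{\frac{r}{2}}(0)$, we restrict the flow to $B_{\frac{r}{2}}(x)$ and rescale. It then suffices to consider a solution in $B_8(0)$ with $H>0$, $M_0 = \emptyset$, and $0 \in M_T$, and to show that
\[\mu := \max\{\mu_1^+,\mu_1^-\}\]
satisfies $\mu(0,T) \leq e^{CT} H(0,T)$. Comparison with shrinking spheres gives $T \geq \frac{32}{n}$. We extend the flow by putting $M_t = \emptyset$ for $t<0$. In this section, $B_\rho$ stands for $B_\rho(0)$, and $C$ depends only on $n$.

\begin{lemma}
\label{area}
We have $|M_t \cap B_7| \leq C$ for all $t$, and $\int_0^T \int_{M_t \cap B_7} H^2 \leq C$.
\end{lemma}

\textbf{Proof.}
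Let $\zeta \geq 0$ be a cutoff function in $B_8$ which equals $1$ on $B_7$. We integrate the identity $\frac{d}{dt} \int_{M_t} \zeta = -\int_{M_t} (H \langle D\zeta,\nu \rangle + H^2 \zeta)$ in time. Using (\ref{coarea}) and $M_0=\emptyset$, we obtain $\int_{M_t} \zeta + \int_0^t \int_{M_s} H^2 \zeta \leq \int_{B_8} |D\zeta| \, dx$. \\

\begin{lemma}
\label{lower.bound}
We have $H \geq \kappa := e^{-CT}$ on $M_t \cap B_5$ for all $t \leq T$.
\end{lemma}

\textbf{Proof.}
Let $f = F(H)$, where $F(s) = \log(1+s^{-1})$. Since $F'<0$ and $F'' \geq (F')^2$, we have $(\partial_t-\Delta) f \leq -|\nabla f|^2$. Moreover, $0 \leq Hf \leq 1$. Let $\zeta \geq 0$ be a cutoff function in $B_7$ which equals $1$ on $B_6$. Then
\begin{align*}
\frac{d}{dt} \int_{M_t} \zeta^2 f
&\leq \int_{M_t} \big ( -2\zeta \, \langle \nabla \zeta,\nabla f \rangle - \zeta^2 \, |\nabla f|^2 + 2\zeta \, |D\zeta| \, Hf \big ) \\
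&\leq \int_{M_t} \big ( |D\zeta|^2 + 2\zeta \, |D\zeta| \big ) \leq C
\end{align*}
by Lemma \ref{area}. Hence, $\int_{M_t \cap B_6} f \leq CT$ for all $t \leq T$. Lemma \ref{mean.value} now gives $f \leq CT$ on $M_t \cap B_5$. \\

\begin{lemma}
\label{measure}
For each $L \geq 1$, we have
\[\int_{T-1}^T |\{x \in M_t \cap B_1 : \mu(x,t) > L\}| \, dt \leq C \, \kappa^{-1} L^{-\frac{1}{2}}.\]
\end{lemma}

\textbf{Proof.}
Put $\sigma = 2/L$ and $\delta = \sigma/\kappa$. If $\delta \geq 1$, the assertion follows from Lemma \ref{area}. We therefore assume that $\sigma \leq \delta < 1$. Let $d_t(p) = \dist(p,M_t)$, and consider the layers
\[N_t^+ = \{p \in B_2 \cap K_t : 0 < d_t(p) < \sigma\}, \qquad N_t^- = \{p \in B_2 \setminus K_t : d_t(p) < \sigma\}.\]
For fixed $p$, the times at which $p \in N_t^\pm$ form an interval. On it, $d_t(p)$ is monotone and varies by at most $\sigma$. Lemmas \ref{distance} and \ref{lower.bound} therefore imply:
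\begin{itemize}
\item[(i)] The set of times at which $p \in N_t^\pm$ has measure at most $\delta$.
\item[(ii)] The set of times at which $p \in N_t^\pm$ and $p$ has a nearest point on $M_t$ with $H > \sigma^{-\frac{1}{2}}$ has measure at most $\sigma^{\frac{3}{2}}$.
\item[(iii)] If $t \leq T-\delta$, then $d_t \geq \sigma$ on $M_{t \pm \delta} \cap B_2$.
\end{itemize}
Let $J = [T-1,T-\delta]$, and let $0 \leq \zeta \leq 1$ be a cutoff function in $B_2$ which equals $1$ on $B_1$. We estimate $\int_J \int_{N_t^\pm} \zeta$ from below and from above.

Fix $t \in J$. The Lipschitz function $\psi = \zeta \, \max\{1-d_t/\sigma,0\}$ equals $\zeta$ on $M_t$, and it vanishes on $M_{t \pm \delta}$ by (iii). We apply the divergence theorem to $\psi\nu$ in the region between $M_t$ and $M_{t \pm \delta}$. Since $\operatorname{div} \nu = H$, this gives
\[\int_{M_t} \zeta \leq \frac{1}{\sigma} \int_{N_t^\pm} \zeta \, dp + \int_{N_t^\pm \cap \Omega} (|D\zeta| + H) \, dp.\]
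By (\ref{coarea}) and Lemma \ref{area}, we have $\int_{B_2 \cap \Omega} H \, dp \leq C$. Integrating over $J$ and using (i), we obtain
\begin{equation}
\label{layer.lower}
\int_J \int_{M_t} \zeta \leq \frac{1}{\sigma} \int_J \int_{N_t^\pm} \zeta + C\delta.
\end{equation}

The pairs $(p,t)$ described in (ii) contribute at most $C\sqrt{\sigma}$ to the right hand side of (\ref{layer.lower}). Every other point of $N_t^\pm$ has the form $p = x \mp s\nu(x,t)$, where $x \in M_t \cap B_3$ is a nearest point, $H(x,t) \leq \sigma^{-\frac{1}{2}}$, and $0 < s \leq \min\{\sigma,1/\mu_1^\pm(x,t)\}$. For such $x$ and $s$, the numbers $1 \mp s\lambda_i$ are nonnegative. The Jacobian of the map $(x,s) \mapsto p$ therefore satisfies
\[\prod_{i=1}^n (1 \mp s\lambda_i) \leq \Big ( 1+\frac{sH}{n} \Big )^n \leq e^{\sqrt{\sigma}}.\]
Moreover, $\zeta(p) \leq \zeta(x)+C\sigma$. Using the area formula and Lemma \ref{area}, we obtain
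\begin{equation}
\label{layer.upper}
\frac{1}{\sigma} \int_J \int_{N_t^\pm} \zeta \leq \int_J \int_{M_t} \zeta \, \min \Big \{ 1,\frac{1}{\sigma\mu_1^\pm} \Big \} + C\sqrt{\sigma}.
\end{equation}
The minimum is less than $\frac{1}{2}$ wherever $\mu_1^\pm > L$. Hence, (\ref{layer.lower}) and (\ref{layer.upper}) imply
\[\int_J |\{x \in M_t \cap B_1 : \mu_1^\pm > L\}| \, dt \leq C(\sqrt{\sigma}+\delta).\]
The interval $[T-\delta,T]$ contributes at most $C\delta$ by Lemma \ref{area}. This completes the proof of Lemma \ref{measure}. \\

We can now prove Theorem \ref{swept.thm}. Note that $\mu \geq 1$. Using Lemma \ref{area} for $L \leq \kappa^{-2}$ and Lemma \ref{measure} for $L \geq \kappa^{-2}$, we find
\[\int_{T-1}^T \int_{M_t \cap B_1} \log \mu \leq C \int_1^{\kappa^{-2}} \frac{dL}{L} + \frac{C}{\kappa} \int_{\kappa^{-2}}^\infty L^{-\frac{3}{2}} \, dL \leq CT.\]
The function $f = \max\{\log(\mu/H),0\}$ is a viscosity subsolution by Lemma \ref{subsolution}, and $f \leq \log \mu + CT$ by Lemma \ref{lower.bound}. Hence, Lemma \ref{mean.value} gives $f(0,T) \leq CT$. This completes the proof of Theorem \ref{swept.thm}.

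\section{Proof of Theorem \ref{initial.thm}}

In this section, $\mu$ denotes either $\mu_R^+$ (the one-sided case) or $\max\{\mu_R^+,\mu_R^-\}$ (the two-sided case). We write $x=(w,z) \in \mathbb{R}^n \times \mathbb{R}$, $e=e_{n+1}$, and $D_\rho = \{w \in \mathbb{R}^n : |w|<\rho\}$.

Fix positive numbers $\Lambda,\tau,T_0$, and put $\beta = \min\{10^{-3},\tau/\Lambda\}$. We call a solution $M_t$, $t \in [0,T]$, \emph{admissible} if the following conditions hold for some $R \geq 1$:
\begin{itemize}
\item The solution is defined in $B_{2R+1}(0)$, $7\tau \leq T \leq T_0$, and $0 \in M_T$.
\item We have $H>0$ on $M_t \cap B_1(0)$ for all $t \in [0,T]$.
\item We have $\mu \leq \Lambda H$ on $M_t \cap B_1(0)$ for all $t \in [0,6\tau]$.
\end{itemize}

\begin{lemma}
\label{flat}
Consider a sequence of admissible solutions along which $\dist(0,M_0) \to 0$. After rotations, all but finitely many of them have the following property. There is a smooth function $v$ on $D_{\frac{1}{16}} \times [5\tau,T]$ such that $v(0,T)=0$, the graph of $v(\cdot,t)$ lies in $M_t$, and the set $\{-\beta \leq z < v(w,t)\}$ lies in the interior of $K_t$. In the two-sided case, the set $\{v(w,t) < z \leq \beta\}$ is disjoint from $K_t$. Moreover, $v$ and all its derivatives tend to $0$ uniformly along the sequence.
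\end{lemma}

\textbf{Proof.}
We omit the index of the sequence and assume that it is large. By $\eta$ we denote a sequence of positive numbers tending to $0$, which may be enlarged finitely many times. We use the following consequence of Lemma \ref{distance}.
\begin{itemize}
\item[($*$)] Suppose that $0 \leq a<b \leq 6\tau$, $p \in K_b \cap B_{\frac{1}{2}}(0)$, and $\dist(p,M_a) \leq d < \frac{1}{2}$. Then there exist $s \in (a,b)$ and $q \in M_s$ such that $H(q,s) \leq \frac{d}{b-a}$ and $q-p = \theta \, \nu(q,s)$ with $0<\theta \leq d$.
\end{itemize}

\textit{Step 1: An interior halfspace.} Applying ($*$) with $p=0$ and $[a,b]=[0,\tau]$, we obtain points $(q_0,s_0)$ with $q_0 \to 0$ and $H(q_0,s_0) \to 0$. We rotate so that $\nu(q_0,s_0)=e$. The inscribed radius at $(q_0,s_0)$ tends to infinity. By comparison with shrinking spheres, $B_1(0) \cap \{z \leq -\eta\}$ lies in the interior of $K_t$ for all $t \in [\tau,T]$. In the two-sided case, we obtain in the same way $K_t \cap B_1(0) \subset \{z \leq \eta\}$.

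\textit{Step 2: We claim that $\dist((w,0),M_\tau) \leq \eta$ for all $w \in \bar{D}_{\frac{1}{4}}$.} Otherwise, along a subsequence, the interior of $K_\tau$ contains a fixed ball $B_\sigma((w_0,0))$ with $|w_0| \leq \frac{1}{4}$ and $\sigma<\frac{1}{4}$. For $|w-w_0| \leq \frac{1}{2}$, let
\[\omega(w) = \gamma \, \big ( e^{-\alpha |w-w_0|^2} - e^{-\alpha/4} \big ).\]
We choose $\alpha$ large and then $\gamma \in (0,\frac{\sigma}{4})$ small, so that $\operatorname{div} \big ( D\omega/\sqrt{1+|D\omega|^2} \big ) > 0$ for $\frac{\sigma}{2} \leq |w-w_0| \leq \frac{1}{2}$. We slide the graph of $\omega-\theta$ upward, from $\theta=\gamma+\eta$ to $\theta=\eta$. Initially, it lies in the interior of $K_\tau$. So do, at all stages, its boundary and its part over $\{|w-w_0| \leq \frac{\sigma}{2}\}$. At any other first point of contact with $M_\tau$, we would have $H<0$. So no contact occurs. Since $\omega(0)>0$, the domain $K_\tau$ contains a fixed ball around the origin. This contradicts $\dist(0,M_\tau) \leq \dist(0,M_0) \to 0$.

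Let $S = \bar{D}_{\frac{1}{10}} \times [-\beta,\beta]$. We call $(q,s)$ \emph{slow} if $s \leq 3\tau$, $q \in M_s$, $\dist(q,S) < 3\beta$, and $\Lambda H(q,s) \leq 20$. In that case, the open ball $B(q,s)$ of radius $\frac{1}{20}$ centered at $q-\frac{1}{20} \nu(q,s)$ lies in the interior of $K_s$. If $s \geq \tau$, this ball is disjoint from $M_\tau$. By the claim, the height of its center then satisfies
\begin{equation}
\label{center}
\Big | z(q) - \frac{1}{20} \, \langle \nu(q,s),e \rangle \Big | \geq \frac{1}{20} - \eta.
\end{equation}

\textit{Step 3: Separating the lower sheet.} Let $\Gamma$ be the open cone of vectors making an angle less than $\frac{\pi}{8}$ with $e$. Let $E^\pm$ be the set of all $p \in S \cap K_{2\tau}$ for which there is a slow point $(q,s)$ with
\[s \leq 2\tau, \qquad |q-p|<3\beta, \qquad q-p \in \pm\Gamma, \qquad \nu(q,s) \in \pm\Gamma.\]
These sets are relatively open in $S \cap K_{2\tau}$, and $0 \in E^+$ by Step 1.

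The two sets are disjoint. Indeed, suppose that $p$ belongs to both, and let $(q^\pm,s^\pm)$ be the corresponding slow points. Then $q^+-q^- \in \Gamma$ and $|q^+-q^-| < 6\beta$. It follows that $q^- \in B(q^+,s^+)$ and $q^+ \in B(q^-,s^-)$. If $s^- \leq s^+$, then $q^-$ lies in the interior of $K_{s^-}$, which is absurd. The case $s^+ \leq s^-$ is symmetric.

The two sets cover $S \cap K_{2\tau}$. Indeed, each $p \in S \cap K_{2\tau}$ satisfies $\dist(p,M_\tau) \leq 2\beta$ by Step 2. By ($*$), there is a slow point $(q,s)$ with $s \in (\tau,2\tau)$ and $q-p=\theta\nu(q,s)$, where $0<\theta \leq 2\beta$. Since $|z(q)| \leq 3\beta$, (\ref{center}) gives $|\langle \nu,e \rangle| \geq 1-60\beta-20\eta > \cos \frac{\pi}{8}$. Thus, $\nu(q,s) \in \pm\Gamma$ and $p \in E^\pm$ for one of the signs.

Moreover, $p \in B(q,s)$. By (\ref{center}), this ball lies in $\{z<\eta\}$ if the sign is $+$, and in $\{z>-\eta\}$ if the sign is $-$. Therefore,
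\begin{equation}
\label{trapped}
S \cap \{z \leq -\eta\} \subset E^+ \subset \{z < \eta\}.
\end{equation}
In the two-sided case, $B(q,s) \subset \{z \leq \eta\}$ by Step 1, so $E^- = \emptyset$.

Since $E^+$ is both open and closed in $S \cap K_{2\tau}$, the hypersurfaces $\tilde{M}_t := M_t \cap E^+$, $t \in [2\tau,T]$, form a smooth, properly embedded flow in $D_{\frac{1}{10}} \times \mathbb{R}$. By (\ref{trapped}), $\tilde{M}_t$ lies in $\{|z| \leq \eta\}$ and meets each vertical line over $D_{\frac{1}{10}}$.

\textit{Step 4: An area bound.} By (\ref{coarea}), we have $\int_{2\tau}^T \int_{\tilde{M}_t} H \leq C\eta$. Hence, there is a time $t_1 \in [2\tau,3\tau]$ at which the points of $\tilde{M}_{t_1}$ that are not slow have area $o(1)$. At a slow point $q \in \tilde{M}_{t_1}$, (\ref{center}) gives $|\langle \nu,e \rangle| \geq 1-40\eta$. If $\langle \nu,e \rangle$ were negative, the vertical segment from $q$ up to height $\beta$ would lie in $K_{t_1}$, hence in $E^+$. This contradicts (\ref{trapped}). So $\langle \nu,e \rangle \geq 1-40\eta$. No two slow points of $\tilde{M}_{t_1}$ lie on the same vertical line, for the lower one would lie in the ball at the upper one. Finally, for $\zeta \geq 0$ we have $\frac{d}{dt} \int_{\tilde{M}_t} \zeta \leq \int_{\tilde{M}_t} |D\zeta| \, H$. Putting these facts together, we obtain
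\begin{equation}
\label{one.sheet}
\int_{\tilde{M}_t} \zeta(w) \leq \int_{\mathbb{R}^n} \zeta(w) \, dw + o(1) \, \|\zeta\|_{C^1}
\end{equation}
for all nonnegative $\zeta \in C_c^1(D_{\frac{1}{10}})$, uniformly for $t \in [3\tau,T]$.

\textit{Step 5: Regularity.} Let $x_0 \in D_{\frac{1}{12}} \times \mathbb{R}$, $t_0 \in [4\tau,T]$, and $\rho=\frac{1}{100}$. Let $G$ be as in the proof of Lemma \ref{mean.value}. By the localized monotonicity formula \cite[Chapter 4]{Eck04}, the quantity
\[\Theta(t) = \int_{\tilde{M}_t} G \, \Big ( 1-\frac{|x-x_0|^2+2n(t-t_0)}{\rho^2} \Big )_+^3\]
is nonincreasing on $[t_0-\sigma^2,t_0)$, provided that $\sigma$ is small. For fixed $\sigma$, (\ref{one.sheet}) gives $\Theta(t_0-\sigma^2) \leq (1+2n\sigma^2\rho^{-2})^3+o(1)$, uniformly in $(x_0,t_0)$.

White's local regularity theorem \cite{Whi05} (see \cite[Chapter 5]{Eck04} for this form) provides a constant $\varepsilon_0(n)>0$ with the following property: if $\Theta \leq 1+\varepsilon_0$ on $[t_0-\sigma^2,t_0)$ for all centers $(x_0,t_0)$ in a parabolic ball of radius $\sigma$, then $|A| \leq C(n)/\sigma$ in the parabolic ball of half the radius. Fixing $\sigma$ small, we obtain uniform curvature bounds for $\tilde{M}_t$ over $D_{\frac{1}{14}}$ for $t \in [\frac{9}{2}\tau,T]$. The interior estimates of \cite{EH91} bound all derivatives of the curvature on smaller sets.

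Since $\tilde{M}_t \subset \{|z| \leq \eta\}$, it follows that, over $D_{\frac{1}{16}}$ and for $t \in [5\tau,T]$, $\tilde{M}_t$ is a union of graphs which tend to $0$ smoothly. By (\ref{one.sheet}), there is exactly one graph. The remaining assertions follow from $0 \in E^+$, from (\ref{trapped}), and from the fact that $E^-=\emptyset$ in the two-sided case. This completes the proof of Lemma \ref{flat}. \\

\begin{lemma}
\label{a.priori}
Every admissible solution satisfies $\mu(0,T) \leq C H(0,T)$, where $C$ depends only on $n,\Lambda,\tau,T_0$.
\end{lemma}

\textbf{Proof.}
By Lemma \ref{flat}, there is a number $\delta \in (0,1)$, depending only on $n,\Lambda,\tau,T_0$, such that $\dist(0,M_0) \leq \delta$ implies the existence of a function $v$ as in that lemma with $\|v\|_{C^4} \leq 1$. If $\dist(0,M_0) > \delta$, the assertion follows from Theorem \ref{swept.thm}, applied in $B_\delta(0)$. We may therefore assume that $v$ exists.

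We view $H$ as a function on $D_{\frac{1}{16}} \times [5\tau,T]$. It is a positive solution of a uniformly parabolic linear equation with bounded coefficients. By the Harnack inequality,
\[\varepsilon := \Lambda \sup_{D_{1/32}} H(\cdot,6\tau) \leq C H(0,T).\]
At time $6\tau$, we have $R^{-1} \leq \mu \leq \varepsilon$ on the graph over $D_{\frac{1}{32}}$. As $H>0$, this gives $|A| \leq C\varepsilon$ there. Let $\ell$ be the affine function tangent to $v(\cdot,6\tau)$ at $w=0$. Since $v$ is decreasing in $t$, we conclude that $v \leq \ell+C\varepsilon$ on $D_{\frac{1}{32}} \times [6\tau,T]$.

Let $x_1 = (0,\ell(0))$ and $\nu_1 = \nu(x_1,6\tau)$. The ball of radius $\varepsilon^{-1}$ centered at $x_1-\varepsilon^{-1}\nu_1$ is disjoint from $M_{6\tau}$. Comparison with shrinking spheres gives $|y-x_1+\varepsilon^{-1}\nu_1|^2 \geq \varepsilon^{-2}-2nT$, that is,
\begin{equation}
\label{sphere}
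\langle x_1-y,\nu_1 \rangle \leq \frac{\varepsilon}{2} \, (|y-x_1|^2+2nT),
\end{equation}
for all $t \in [6\tau,T]$ and all $y \in M_t$. In particular, $v \geq \ell-C\varepsilon$ on $D_{\frac{1}{32}} \times [6\tau,T]$. The function $v-\ell$ solves the linear equation
\[\partial_t (v-\ell) = \sum_{i,j=1}^n \Big ( \delta_{ij} - \frac{D_i v \, D_j v}{1+|Dv|^2} \Big ) \, D_i D_j (v-\ell).\]
Schauder estimates therefore give $\|v(\cdot,T)-\ell\|_{C^2(D_{1/64})} \leq C\varepsilon$. Writing $\nu_0 = \nu(0,T)$, we obtain $|x_1|+|\nu_0-\nu_1| \leq C\varepsilon$.

Now let $y \in M_T$. If $|y| \geq \beta$, then (\ref{sphere}) gives $\langle -y,\nu_0 \rangle \leq C\varepsilon \, (1+|y|^2) \leq C\varepsilon \, |y|^2$. If $|y|<\beta$, then $y$ lies on or above the graph of $v(\cdot,T)$, and the same inequality follows from $|D^2 v| \leq C\varepsilon$. Since $R^{-1} \leq \varepsilon$, we conclude that $\mu_R^+(0,T) \leq C\varepsilon \leq C H(0,T)$.

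In the two-sided case, the exterior ball at $x_1$ gives (\ref{sphere}) with $\nu_1$ replaced by $-\nu_1$, and each $y \in M_T$ with $|y|<\beta$ lies on the graph. The same argument then bounds $\mu_R^-(0,T)$. This completes the proof of Lemma \ref{a.priori}. \\

From now on, $M_t$ is a solution as in Theorem \ref{initial.thm}, and $Q := \mu/H$.

\begin{lemma}
\label{improve}
Suppose that $x_0 \in M_{t_0}$, $t_0>0$, $\bar{B}_\rho(x_0) \subset B_r(0)$, and $Q \leq \Lambda'$ in $\bar{B}_\rho(x_0) \times [0,t_0]$. Then
\[Q(x_0,t_0)^n \leq \Lambda^n + 2(n+1) \, (\Lambda')^n \, e^{-\frac{\rho^2}{4(n+1)t_0}}.\]
\end{lemma}

\textbf{Proof.}
For $a>0$, let $\psi = e^{a^2 t} \sum_{i=1}^{n+1} \cosh(a \langle x-x_0,e_i \rangle)$. The coordinate functions solve the heat equation on $M_t$, and their gradients have length at most $1$. Hence, $(\partial_t-\Delta) \psi \geq 0$. Moreover, $\psi \geq \frac{1}{2} \, e^{a\rho/\sqrt{n+1}}$ on $\partial B_\rho(x_0)$. By Lemma \ref{subsolution} and the maximum principle,
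\[Q^n \leq \Lambda^n + 2 \, (\Lambda')^n \, e^{-a\rho/\sqrt{n+1}} \, \psi\]
in $\bar{B}_\rho(x_0) \times [0,t_0]$. We now take $a = \frac{\rho}{2t_0\sqrt{n+1}}$. \\

\begin{lemma}
\label{short.time}
There is a constant $\theta = \theta(n,\Lambda)>0$ such that $Q(x,t) \leq 2\Lambda$ whenever $x \in M_t \cap B_r(0)$ and $t < \theta \, (r-|x|)^2$.
\end{lemma}

\textbf{Proof.}
By approximating $r$ from below, we may assume that the hypotheses hold on the closed ball $\bar{B}_r(0)$. Then $Q<2\Lambda$ there for a short time. Suppose that $Q \geq 2\Lambda$ somewhere in $B_r(0)$. Among all such points, let $(x_0,t_0)$ minimize $t/(r-|x|)^2$. Put $d = r-|x_0|$ and $\theta_0 = t_0/d^2$. We must bound $\theta_0$ from below, so we may assume that $\theta_0 \leq \frac{1}{16}$.

By minimality, $Q<2\Lambda$ in $B_{\frac{d}{2}}(x_0) \times [0,\frac{t_0}{4}]$. Let $0<t \leq t_0$ and $x \in M_t \cap \bar{B}_{\frac{d}{4}}(x_0)$. Then $B_{\sqrt{t}}(x) \subset B_{\frac{d}{2}}(x_0)$. After rescaling $B_{\sqrt{t}}(x)$ to the unit ball, the flow up to time $t$ is admissible with parameters $2\Lambda$, $\tau=\frac{1}{24}$, and $T_0=1$. Lemma \ref{a.priori} gives $Q(x,t) \leq \Lambda'$, where $\Lambda' \geq \Lambda$ depends only on $n$ and $\Lambda$. Applying Lemma \ref{improve} with $\rho=\frac{d}{4}$, we obtain
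\[(2\Lambda)^n \leq \Lambda^n + 2(n+1) \, (\Lambda')^n \, e^{-\frac{1}{64(n+1)\theta_0}}.\]
This bounds $\theta_0$ from below, and completes the proof of Lemma \ref{short.time}. \\

We can now finish the proof of Theorem \ref{initial.thm}. Let $x \in M_t \cap B_{\frac{3r}{4}}(0)$. If $t < \frac{\theta r^2}{16}$, then $Q(x,t) \leq 2\Lambda$ by Lemma \ref{short.time}. Otherwise, we rescale $B_{\frac{r}{8}}(x)$ to the unit ball. By Lemma \ref{short.time}, the flow up to time $t$ is then admissible with parameters $2\Lambda$, $\tau=\frac{\theta}{6}$, and any $T_0 \geq 64T/r^2$. Lemma \ref{a.priori} therefore shows that $Q \leq \Lambda'$ in $B_{\frac{3r}{4}}(0) \times [0,T]$, where $\Lambda'$ depends only on $n$, $\Lambda$, and an upper bound for $T/r^2$. Finally, we apply Lemma \ref{improve} with $\rho=\frac{r}{4}$. This gives
\[Q(x,t) \leq \Big ( \Lambda^n + 2(n+1) \, (\Lambda')^n \, e^{-\frac{r^2}{64(n+1)t}} \Big )^{\frac{1}{n}} \leq \Lambda + C \, e^{-\frac{r^2}{64(n+1)t}}\]
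for all $t \in (0,T]$ and all $x \in M_t \cap B_{\frac{r}{2}}(0)$. This completes the proof of Theorem \ref{initial.thm}.

\end{document}
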